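\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{maincor}{Main Corollary}
\newtheorem*{quest}{Question}
\newtheorem*{QAL}{Quasi-Additivity Law}
\newtheorem*{CL}{Covering Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\HH{\mathbb{H}}
\def\cE{\mathcal{E}}
\def\cW{\mathcal{W}}
\def\cX{\mathcal{X}}
\def\eps{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{On the realization and rigidity of multicritical Herman curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

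\begin{abstract}
Consider a rational map with an invariant Jordan curve which separates two superattracting fixed points, contains all other critical points, and carries an irrational rotation. The combinatorics of the map consists of the angles $S^+$ and $S^-$ of the outer and inner critical points. For rotation numbers of bounded type, Lim proved that every combinatorics is realized by a unique map for which the curve is a quasicircle, and he posed the problem of realization and rigidity for general rotation numbers.

We solve this problem. A quasicircle with rotation number $[a_1,a_2,\ldots]$ and combinatorics $(S^+,S^-)$ exists if and only if
$$\sup_n\ a_{n+1}\dist_H(q_nS^+,q_nS^-)<\infty,$$
where $q_n$ are the closest return times, and the map is then unique. We also show that for almost every rotation number all combinatorics are realized by Jordan curves, and almost none by quasicircles.
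\end{abstract}

\tableofcontents

\section{Introduction}

\begin{definition}\label{def:curve}
Let $d_+,d_-\ge2$, and let $f$ be a rational map of degree $d=d_++d_--1$ which fixes $\infty$ and $0$ with local degrees $d_+$ and $d_-$. A \emph{Herman curve} of $f$ is a Jordan curve $H$ which separates $0$ from $\infty$, contains all other critical points, and has a positively oriented parametrization $\gamma:\R/\Z\to H$ with
$$f(\gamma(x))=\gamma(x+\theta),\qquad \theta\in(0,1)\ \text{irrational}.$$
If $H$ is a quasicircle, it is called a \emph{Herman quasicircle}.
\end{definition}

These are the Herman curves ``of the simplest configuration'' of \cite{Lim1,Lim2}. Let $Y^+\ni\infty$ and $Y^-\ni0$ be the two sides of $H$. The side $Y^\pm$ contains $d_\pm-1$ preimages of $Y^\mp$, called \emph{bubbles}, each attached to $H$ at a critical point (Lemma \ref{bubbles}). The angles of the points of attachment form an unordered $(d_\pm-1)$-tuple $S^\pm$ in $\R/\Z$. The pair $(S^+,S^-)$, defined up to a common translation, is the \emph{combinatorics} of $f$.

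The classical example is the unit circle of a Blaschke product which restricts to a critical circle map. There $S^+=S^-$, and the geometry is controlled by the real bounds of Herman and \'Swi\k{a}tek \cite{Sw}. Petersen \cite{Pe} extended these bounds to invariant curves already known to be quasicircles. Eremenko asked for Herman curves other than circles. Yang \cite{Ya} found smooth ones, free of critical points, for certain Brjuno numbers of high type. Lim constructed curves as in Definition \ref{def:curve} by degenerating Herman rings.

\begin{theorem}[W. R. Lim \cite{Lim1,Lim2}]\label{lim}
If $\theta$ is of bounded type, then every combinatorics is realized by a map with a Herman quasicircle of rotation number $\theta$. This map is unique up to linear conjugacy.
\end{theorem}

The bounds behind this theorem depend on the largest partial quotient of $\theta$. Bounds uniform in $\theta$ are known for polynomial Siegel disks, by Dudko and Lyubich \cite{DL} and by Dudko, Luo and Zhang \cite{DLZ}. In that setting the geometry on one side of the curve is that of a rotation, while for a Herman curve it is unknown on both sides. The following problem is stated as open in \cite[\S1.2]{Lim2}.

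\begin{quest}
What happens to realization and rigidity for a general irrational $\theta$ and general $d_+,d_-$?
\end{quest}

Let $p_n/q_n$ be the convergents of $\theta=[a_1,a_2,\ldots]$, with $p_0/q_0=0/1$, and set
$$M_n=a_{n+1}\dist_H(q_nS^+,q_nS^-),\qquad M=\sup_{n\ge0}M_n,$$
where $\dist_H$ is the Hausdorff distance between subsets of $\R/\Z$.

\begin{mainthm}
Fix an irrational $\theta$ and a combinatorics $(S^+,S^-)$.

\smallskip\noindent
1) A map with a Herman quasicircle realizing these data exists if and only if $M<\infty$.

\smallskip\noindent
2) Such a map is unique up to linear conjugacy. The dilatation of its quasicircle is at most $(2+M)^C$, where $C$ depends only on $d$.

\smallskip\noindent
3) If $M_n$ grows at most polynomially in $n$, the data are realized by a map with a Herman curve.
\end{mainthm}

\begin{remark}
For cubic maps with critical angles $0$ and $\delta$, the criterion reads $\sup a_{n+1}\dist(q_n\delta,\Z)<\infty$. Its necessity is a relative of the orbit-flexibility of critical circle maps found by de Faria and Guarino \cite{dFG}. We do not claim that the growth condition in part 3) is sharp, or that uniqueness holds among curves which are not quasicircles.
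\end{remark}

\begin{maincor}
If $S^+$ and $S^-$ coincide as sets, they are realized for every irrational $\theta$ by a quasicircle whose dilatation is bounded in terms of $d$. If $\theta$ is of unbounded type, almost no combinatorics is realized by a quasicircle. For almost every $\theta$, every combinatorics is realized by a Herman curve.
\end{maincor}

\begin{proof}
In the first case $M=0$. The combinatorics with $M_n\le B$ form a set of measure $O(B/a_{n+1})$, which gives the second claim. The third follows from $M_n\le a_{n+1}$, since $a_n=O(n^2)$ for almost every $\theta$.
\end{proof}

As in \cite{DL}, we prove uniform bounds and pass to a limit from bounded type. Only the existence part of Theorem \ref{lim} is used. The bounds are formulated in Section \ref{statements}, after the necessary background.

\section{Preliminaries}

Unless stated otherwise, $C$ and the constants in $\lesssim$, $\asymp$ and $O(\cdot)$ depend only on $d$. The extremal width of a curve family is denoted by $\cW$. For a ring domain, $\cW$ is the reciprocal of the modulus. See \cite{Ah} for standard facts on extremal length and quasiconformal maps.

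\subsection{Rotations}

Set $\ell_{-1}=1$ and $\ell_n=|q_n\theta-p_n|$. Then
$$\ell_{n-1}=a_{n+1}\ell_n+\ell_{n+1},\qquad \tfrac12<q_{n+1}\ell_n\le1,\qquad \ell_{n+2}<\tfrac12\ell_n,\qquad q_{n+2}\ge2q_n.$$
We will often use the following facts. Any $q_{n+1}$ consecutive points of an orbit cut the circle into arcs with lengths in $[\ell_n,2\ell_n)$. Any $2q_{n+1}$ consecutive points cut it into arcs of length at most $\ell_n$.

Subsets of $\R/\Z$ are identified with periodic subsets of $\R$. A \emph{measure} is the periodic lift of a non-atomic probability measure of full support. An \emph{$n$-cell} is any closed interval of length $\ell_n$. When $n$ is understood, $\hat I$ is the interval $I$ with a cell attached at each end. For a measure $m$ put
$$m_n(x)=m([x-\ell_n,x+\ell_n]),\qquad K_n(m)=\max_x\left|\log\frac{m([x,x+\ell_n])}{m([x-\ell_n,x])}\right|.$$
Clearly,
\begin{gather}
m(\hat I)\le 3e^{K_n(m)}\,m(I)\quad\text{if } |I|\ge\ell_n,\label{pad}\\
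m([x,x\pm\ell_n])\ge\big(1+e^{-K_{n+2}(m)}\big)\,m([x,x\pm\ell_{n+2}]).\label{decay}
\end{gather}
For a non-empty set $S\subset\R/\Z$ of at most $d$ points, let
$$Z_T(S)=\bigcup_{0\le k<T}(S-k\theta),\qquad w^S_n(x)=\big(1+a_{n+1}\dist(q_nx,q_nS)\big)^{-2},$$
the distance being taken in $\R/\Z$. The set $Z_{q_n}(S)$ is within Hausdorff distance $\ell_n$ of $S+q_n^{-1}\Z$, and $a_{n+1}q_n\ell_n\asymp1$. Hence
\begin{equation}\label{wn}
w_n^S(x)\asymp\big(1+\dist(x,Z_{q_n}(S))/\ell_n\big)^{-2}.
\end{equation}

\subsection{Bubbles and inverse branches}

Let $U^+\ni\infty$ and $U^-\ni0$ be the corresponding components of the complement of $f^{-1}(H)$.

\begin{lemma}[cf.\ \cite{Lim1}]\label{bubbles}
The set $Y^\pm\setminus f^{-1}(H)$ consists of $U^\pm$ and $d_\pm-1$ bubbles. The closure of a bubble is mapped homeomorphically onto $\overline{Y^\mp}$ and meets $H$ in one point. These points are exactly the critical points on $H$. The Fatou set is the union of the basins of $0$ and $\infty$.
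\end{lemma}

\begin{proof}
Each $Y^\pm$ contains one critical value. So all components of $f^{-1}(Y^\pm)$ are disks, and $f$ is univalent on those other than $U^\pm$. By the argument principle, $f$ has one more pole than zeros in $Y^+$. It has at least $d_+$ poles and at most $d-d_-=d_+-1$ zeros there, and the first claim follows.

The graph $f^{-1}(H)$ is connected and branches exactly at the critical points on $H$. Each of its edges off $H$ borders a bubble. Thus every bubble touches $H$, and every critical point on $H$ is touched. All edges of $H$ border $U^+$. A bubble in $Y^+$ touching $H$ twice would separate one of them from $\infty$, which is impossible. The side $Y^-$ is symmetric.

The critical orbits on $H$ do not converge to cycles. A rotation domain would have its boundary in $H$, so it would contain $Y^+$ or $Y^-$. The last claim now follows from the classification of Fatou components.
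\end{proof}

Let $m^\pm$ be the harmonic measures of $H$ seen from $\infty$ and $0$, pulled back by $\gamma$, and let $h^\pm:\R\to\R$ be their primitives. There are $1$-periodic universal coverings $\pi^\pm:\HH\to Y^\pm\setminus\{0,\infty\}$, one conformal and one anticonformal, with boundary values $\pi^\pm\circ h^\pm=\gamma$. The curve $H$ is a quasicircle if and only if the welding $h^+\circ(h^-)^{-1}$ is quasisymmetric. When one side is fixed, we drop the sign from $m,h,\pi,S,Y$.

\begin{lemma}\label{branch}
Fix a side and $T\ge1$. There is a univalent map $\Psi:\HH\to\HH$ such that $f^T\circ\pi\circ\Psi=\pi$ and $\im\Psi(z)\to\infty$ as $\im z\to\infty$, with the following property. For each component $E$ of $\R\setminus Z_T(S)$ there is an integer $\nu(E)$ such that $\Psi$ extends by reflection across the interval $E^*=h(E+T\theta)+\nu(E)$, and
$$\Psi\big(h(x+T\theta)+\nu(E)\big)=h(x),\qquad x\in E.$$
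The integers $\nu(E)$ strictly increase from left to right. In particular, the intervals $E^*$ are at least $1$ apart.
\end{lemma}

\begin{proof}
For $T=1$, lift the inverse of the covering $f:U^\pm\setminus\{0,\infty\}\to Y^\pm\setminus\{0,\infty\}$. The boundary of $U^\pm$ follows $H$ and goes around each bubble at its point of attachment. The boundary of a bubble covers $H$ once, so $\nu$ jumps by the number of bubbles at that point. For general $T$, iterate $\Psi$ and the increasing map $x\mapsto x+\theta+\nu(x)$.
\end{proof}

\subsection{Lenses and widths}

For a closed interval $J$ with $|J|<1$, let $D^\pm(J)\subset\HH$ be the half-disk with diameter $h^\pm(J)$. The \emph{lens} over $J$ is the Jordan domain
$$V(J)=\pi^+(D^+(J))\cup\gamma(\operatorname{int}J)\cup\pi^-(D^-(J))\subset\C^*.$$
For a closed interval $I\subset\operatorname{int}J$, set $W(I,J)=\cW(V(J)\setminus\gamma(I))$.

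\begin{lemma}\label{pull}
The component of $f^{-T}(V(J))$ containing $\gamma(\operatorname{int}J-T\theta)$ is simply connected and meets $H$ only along this arc. The degree of $f^T$ on it is at most $d^{\,e}$, where $e$ is the number of $k\in\{1,\dots,T\}$ for which $J-k\theta$ meets $S^+\cup S^-$.
\end{lemma}

\begin{proof}
Pull back one step at a time. Let $V\subset\C^*$ be a disk which meets $H$ in an open arc. Its critical values lie on a compact subarc $\sigma$. The set $f^{-1}(\sigma)$ omits an arc of $H$ and an arc of the boundary of each bubble, so it is a union of trees. Since $f$ is a covering over the ring $V\setminus\sigma$, the components of $f^{-1}(V)$ are disks. The rest follows because $f$ is injective on $H$.
\end{proof}

Call a continuous $u:\R\to[0,1]$ a \emph{test function} for $(I,J)$ if $u=1$ on $I$ and $u=0$ off $J$. Put
$$\cE(u)=\sum_\pm\iint\left(\frac{u(x)-u(y)}{h^\pm(x)-h^\pm(y)}\right)^2dm^\pm(x)\,dm^\pm(y).$$

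\begin{lemma}\label{energy}
If $H$ is a quasicircle and $u$ is a test function for $(I,J)$, then $W(I,J)\lesssim\cE(u)$. If $I'\subset I$ is an interval and both components of $I\setminus I'$ have $m^\pm$-mass at least $100\,m^\pm(I')$, for both signs, then also $\cW(V(J)\setminus\overline{V(I')})\lesssim\cE(u)$.
\end{lemma}

\begin{proof}
Let $P^\pm$ be the harmonic extension of $u\circ(h^\pm)^{-1}$ to $\HH$. By Douglas' formula, the two Dirichlet integrals add up to $\cE(u)/2\pi$. Let $z^*$ be the reflection of $z$ in the semicircle bounding $D^\pm(J)$. The functions $P^\pm(z)-P^\pm(z^*)$ glue to a continuous function on $V(J)$ which vanishes on the boundary and equals $1$ on $\gamma(I)$. It has Dirichlet integral $O(\cE(u))$, since quasicircles are removable for continuous Sobolev functions. This gives the first claim.

For $z\in D^\pm(I')$, the harmonic measure of $\R\setminus h^\pm(I)$ is less than $1/100$. Hence $P^\pm(z)\ge0.99$ and $P^\pm(z^*)\le0.01$, which gives the second claim.
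\end{proof}

Widths are bounded from below as follows. Fix a side and two adjacent cells $A,I$ with $m(A)>m(I)$. Let $\Gamma(A,I)$ be the family of semicircles in $\HH$ centered at the midpoint of $h(I)$, with radii between $m(I)/2$ and $m(A)/2$. They start on $h(A)$ and pass over $h(I)$. The map $\pi$ is injective on their union, and
\begin{equation}\label{semi}
\cW(\Gamma(A,I))\asymp\log\frac{m(A)}{m(I)}.
\end{equation}

\subsection{Two theorems of Kahn and Lyubich}

The next two results are from \cite{KL}. They are stated there for Jordan disks. The forms below follow by approximating arcs from outside and domains from inside.

\begin{QAL}
Let $B_1,\dots,B_\lambda$ be disjoint compact arcs in a disk $V$. Let $\mathsf X$ be the width of the curves joining $\bigcup B_j$ to $\partial V$, let $\mathsf Y=\sum_j\cW(V\setminus B_j)$, and let $\mathsf Z$ be the sum over $j$ of the widths of the curves joining $B_j$ to $\partial V\cup\bigcup_{i\ne j}B_i$. Then
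$$\mathsf Y\le\max\{C(\lambda),\sqrt{2\mathsf X\mathsf Z}\}.$$
\end{QAL}

\begin{CL}
Let $F:U\to V$ be a proper holomorphic map of degree $D$ between disks. Let $B$ be a compact arc in a disk $B'\subset V$. Let $\Lambda\subset\Lambda'$ be components of their preimages, and let $D'$ be the degree of $F$ on $\Lambda'$. Then for every $\kappa\ge1$,
$$\cW(U\setminus\Lambda)\le\max\big\{C(\kappa,D),\ \kappa^{-1}\cW(B'\setminus B),\ 2\kappa D'^{\,2}\,\cW(V\setminus B)\big\}.$$
\end{CL}

\section{Statement of results}\label{statements}

A \emph{gauge} is a non-decreasing sequence $L=(L_n)_{n\ge0}$ with $L_0\ge1$ and $L_{n+j}\le(1+j)L_n$. We will use constant gauges and multiples of $\log(n+3)$.

\begin{definition}
A measure $m$ is \emph{$(S,L)$-regular} if for all $n\ge0$ and $x\in\R$,
$$K_n(m)\le L_n,\qquad \left|\log\frac{m_n(x)}{m_{n-1}(x)}-\log w_n^S(x)\right|\le L_n.$$
\end{definition}

Let $f$ have a Herman quasicircle, with any irrational rotation number, and put $K_n=\max_\pm K_n(m^\pm)$. The Main Theorem rests on three statements.

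\begin{proposition}\label{scaling}
If $L$ is a gauge and $K_n\le L_n$ for all $n$, then $m^\pm$ is $(S^\pm,CL)$-regular.
\end{proposition}

\begin{proposition}\label{improve}
Let $L$ be a gauge with $K_n\le L_n$ and $\log(1+M_n)\le L_n$ for all $n$. Then for every $\eps>0$ and all $n$,
$$K_n\le\eps L_n+C(\eps,d).$$
\end{proposition}

\begin{proposition}\label{finite}
The sequence $K_n$ is bounded, by a constant which may depend on $f$.
\end{proposition}

They are proved in Sections \ref{sec:scaling}, \ref{sec:improve} and \ref{sec:cross}. It is essential that Proposition \ref{scaling} is linear in $L$.

Let $b$ be a gauge with $\log(1+M_n)\le b_n$. By Proposition \ref{finite}, $K=\max\{1,\sup K_n/b_n\}$ is finite. Proposition \ref{improve} with $L=Kb$ and $\eps=1/2$ gives $K\le C$. A second application gives
\begin{equation}\label{apriori}
K_n\le\eps b_n+C(\eps,d)\qquad\text{for all }\eps>0,\ n\ge0.
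\end{equation}
Moreover, $w_n^{S^+}$ and $w_n^{S^-}$ differ by a factor of at most $(1+M_n)^2$. So Proposition \ref{scaling} has the following consequence:
\begin{equation}\label{both}
\text{if } K_n\le L_n \text{ and } \log(1+M_n)\le L_n \text{ for all } n,\ \text{ then } m^\pm \text{ are } (S^+,CL)\text{- and } (S^-,CL)\text{-regular}.
\end{equation}

\section{A model measure}

\begin{lemma}\label{model}
For every $S$ there is an $(S,C)$-regular measure $\mu=\mu^S$. For $\lambda\ge2$ it satisfies
\begin{gather}
\mu([x-\lambda\ell_n,x+\lambda\ell_n])\le e^{C\log^2\lambda}\mu_n(x)\quad\text{for all }x,\label{up}\\
\mu_n(x)\le e^{C\log^2\lambda}\mu_r(x)\quad\text{if } x\in S+k\theta,\ \ r\ge n,\ \ |k|,q_r\le\lambda q_{n+1}.\label{down}
\end{gather}
\end{lemma}

\begin{proof}
Write $w_k=w_k^S$ and $\rho_n=w_0w_1\cdots w_n$, with $\rho_{-1}=1$. We have
\begin{equation}\label{wlip}
w_k(x)/w_k(y)\le\big(1+a_{k+1}\dist(q_k(x-y),\Z)\big)^2.
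\end{equation}
For $|x-y|\le\lambda\ell_n$ this gives
\begin{equation}\label{rho}
|\log\rho_n(x)-\log\rho_n(y)|\le2\sum_{k\le n}\log(1+\lambda q_{k+1}/q_{n+1})\lesssim\log^2\lambda.
\end{equation}

First let $\mu$ be the normalization of $\rho_N\,dx$. For $0\le n\le N$, let $t(x)$ be the integral of $\rho_N/\rho_n$ over $[x,x+\ell_n]$. By \eqref{wlip}, translation by $j\theta$ with $0\le j<2q_{n+1}$ changes the logarithm of the integrand by at most
$$2\sum_{k>n}a_{k+1}j\ell_k\le2\sum_{k>n}j/q_k\lesssim1.$$
Any $n$-cell is covered modulo $1$ by three such translates of $[x,x+\ell_n]$. So all values of $t$ are comparable. With \eqref{rho}, this shows that $\mu([x,x+\ell_n])\asymp t_n\rho_n(x)$ for some $t_n$ independent of $x$. The same holds trivially for $n=-1$. In particular $K_n(\mu)\lesssim1$.

Integrate $\mu_n(y)/\ell_n\asymp t_n\rho_{n-1}(y)w_n(y)/\ell_n$ over $|y-x|\le\ell_{n-1}$. The integral of $w_n/\ell_n$ is comparable to $1$, so $\mu_{n-1}(x)\asymp t_n\rho_{n-1}(x)$. Hence $\mu_n/\mu_{n-1}\asymp w_n$.

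Now take a weak limit as $N\to\infty$. It has no atoms by \eqref{decay}, so the estimates persist. Inequality \eqref{up} follows from \eqref{rho}. In \eqref{down} we have $r-n\lesssim\log\lambda$, and $w_i(x)\ge(1+|k|/q_i)^{-2}\ge(1+\lambda)^{-2}$ for $i>n$.
\end{proof}

\begin{lemma}\label{compare}
Let $m$ be $(S,L)$-regular, let $\mu=\mu^S$ and $j\ge1$, and let $J$ be an interval with $|J|\ge\ell_n$.

\noindent 1) If $I,I'\subset J$ are adjacent intervals with $\mu(I)=\mu(I')\ge2^{-j}\mu(J)$, then $|\log(m(I)/m(I'))|\lesssim jL_n$.

\noindent 2) If $I\subset J$ is an interval with $\mu(I)\ge2^{-j}\mu(J)$, then $\log(m(J)/m(I))\lesssim j^2L_n$.
\end{lemma}

\begin{proof}
Let $\delta_k=\log(m_k/\mu_k)$. Then $\delta_{-1}=0$ and $|\delta_k-\delta_{k-1}|\lesssim L_k$, and $\delta_k$ varies by $O(L_k)$ on a $k$-cell. Let $x$ be the common endpoint of $I$ and $I'$. Let $k\ge0$ be minimal with $\ell_k\le|I|$, and define $k'$ in the same way for $I'$. Covering $I$ by $k$-cells contained in it, with multiplicity at most $2$, we get
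$$\log(m(I)/\mu(I))=\delta_{k-1}(x)+O(L_k),$$
and similarly for $I'$.

We have $\mu(I)\gtrsim\mu_k(x)$ and $\mu(J)\gtrsim\mu_n(x)$. If $k\ge1$, then also $\mu(I)\le\mu_{k-1}(x)$. The same holds for $I'$. By \eqref{decay}, $\mu_{i+2}(x)\le(1-1/C)\mu_i(x)$. Therefore $|k-k'|\lesssim1$ and $k,k'\le n+Cj$, and 1) follows.

For 2), note that $I$ contains an interval obtained from $J$ by $O(j)$ successive $\mu$-bisections, and apply 1) to each bisection.
\end{proof}

\begin{lemma}\label{tent}
Let $m^+$ and $m^-$ be $(S,L)$-regular, and let $|I|\ge\ell_n$. Suppose that both components of $J\setminus I$ have $\mu^S$-mass at least $2^{-j}\mu^S(I)$, where $j\ge1$. Then $(I,J)$ has a test function with $\cE(u)\lesssim j^2L_n$.
\end{lemma}

\begin{proof}
Use a primitive of $\mu^S$ as a coordinate, scaled so that $I=[0,1]$. Let $u$ be affine on the two ramps $[-2^{-j},0]$ and $[1,1+2^{-j}]$, and locally constant elsewhere. For either side and a dyadic interval $Q\subset[-4,5]$ of length $2^{-i}$, $i\ge0$, Lemma \ref{compare} gives
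$$\iint_{Q\times(\R\setminus3Q)}\frac{dm(x)\,dm(y)}{(h(x)-h(y))^2}=\sum_{Q'}\log\Big(1+\frac{m(Q)}{m(Q')}\Big)\lesssim(1+i)L_n,$$
where $Q'$ runs over the two neighbors of $Q$.

Sort the pairs $(x,y)$ by the first $i\ge0$ for which their dyadic intervals of length $2^{-i}$ are neither equal nor adjacent. If $u(x)\ne u(y)$, one of these intervals is within distance $2^{2-i}$ of a ramp when $i\ge1$, and meets the support of $u$ when $i=0$. There are $O(\max\{1,2^{i-j}\})$ such intervals, and $|u(x)-u(y)|\lesssim\min\{1,2^{j-i}\}$. Therefore
$$\cE(u)\lesssim\sum_{i\ge0}\min\{1,2^{j-i}\}(1+i)L_n\lesssim j^2L_n.\qedhere$$
\end{proof}

\section{Bounds on the scaling ratios}\label{sec:scaling}

Here we prove Proposition \ref{scaling}. Fix a side and a level $n$. Write $\ell=\ell_n$ and $Z=Z_{q_n}(S)$, and call the components of $\R\setminus Z$ \emph{gaps}. We assume $q_n\theta\equiv\ell\pmod1$; the other case is its mirror image. In this section $P\preceq Q$ means $P\le e^{CL_n}Q$, and $P\approx Q$ means $P\preceq Q\preceq P$. Let $\Psi$ be the map of Lemma \ref{branch} for $T=q_n$.

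\begin{lemma}\label{gap}
Let $E_-$ and $E_+$ be gaps, with $E_-$ to the left of $E_+$, and let $I=[\alpha,\beta]$ be the interval between them, possibly a point. Then $\min\{m(E_-),m(E_+)\}\preceq m(\hat I)$.
\end{lemma}

\begin{proof}
Let $r=m(\hat I)$ and $R=\min m(E_\pm)\le1$. We may assume that $X=\log(R/r)$ exceeds a large multiple of $L_n$. Let $p$ be the left endpoint of $E_+^*$. The map $\psi(\zeta)=\Psi(p+\zeta)-h(\beta)$ is univalent and omits $0$ on $(\C\setminus\R)\cup(0,|E_+^*|)$.

If $y\in E_+$ and $m([\beta,y])\ge r$, then $y-\beta\ge\ell$, and \eqref{pad} gives $m([\beta+\ell,y+\ell])\approx m([\beta,y])$. Hence there are $r_1\approx r$ and $R_1\approx R$, with $r\le r_1<R_1<\frac12\min\{R,|E_+^*|\}$, such that $\psi(t)\approx t$ on $[r_1,R_1]$. By Koebe's theorem, $|\psi(\zeta)|\asymp\psi(|\zeta|)$ on the sector
$$r_1\le|\zeta|\le R_1,\qquad 0<\arg\zeta<3\pi/4.$$
Thus $\Psi$ maps the radii of this sector, placed at $p$, to curves which cross the half-annulus
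$$\{z\in\HH:\ e^{CL_n}r<|z-h(\beta)|<e^{-CL_n}R\}.$$
The same holds for the mirror sector at the right endpoint of $E_-^*$, because $h(\beta)-h(\alpha)\le r$.

The two vertices are at least $1$ apart. So the sectors are disjoint, their images are disjoint, and the widths add:
$$2\cdot\frac{3\pi/4}{X}\le\frac{\pi}{X-CL_n}.$$
Hence $X\le3CL_n$.
\end{proof}

\begin{lemma}\label{tips}
For $z\in Z$ we have $m_n(z)\approx m_{n-1}(z)$.
\end{lemma}

\begin{proof}
Call an interval heavy if its mass is $\succeq m_{n-1}(z)$. There are $O(1)$ points of $Z$ within distance $\ell_{n-1}$ of $z$. So there are heavy gaps $E_-$ and $E_+$ on the two sides of $z$, with $O(1)$ points of $Z$ between them. Let $I\ni z$ be the interval between them. By Lemma \ref{gap}, $\hat I$ is heavy.

If $|I|\le\ell$, we are done. Otherwise $I$ is heavy by \eqref{pad}, so it contains a heavy gap. Replace $E_-$ or $E_+$ by this gap, keeping $z$ in between, and repeat. The process stops after $O(1)$ steps.
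\end{proof}

The next statement is Yoccoz's lemma on almost parabolic maps \cite{dFdM}. We give a proof because we need the dependence of the constants on $L_n$. Together with \eqref{wn}, it proves Proposition \ref{scaling}.

\begin{lemma}
If $x$ lies in a gap $E=(\alpha,\beta)$, then $m_n(x)\approx m_{n-1}(x)\,(1+\dist(x,\partial E)/\ell)^{-2}$.
\end{lemma}

\begin{proof}
Since $|E|<2\ell_{n-1}$, we can rescale $m$ and $h$ so that $m_{n-1}\approx1$ on $E$. On $\Delta=h(\overline E)$ define $G(h(x))=h(x+\ell)$ and $g(y)=G(y)-y$. Then $g(h(x))\approx m_n(x)$, and $|\Delta|\preceq1$ and $g\preceq1$. Also, $\int dy/g\approx1$ over the $h$-image of any cell in $\overline E$.

By Lemma \ref{branch}, $G^{-1}$ extends to a holomorphic self-map of $\HH$. So $G$ has non-positive Schwarzian derivative, that is, $\varphi=(G')^{-1/2}$ is convex.

Let $\eta$ be the minimum of $g(h(x))$ over $\dist(x,\partial E)\le2\ell$. By Lemma \ref{tips}, $\eta\approx1$. Let $\eps=g(y_*)$ be the minimum of $g$ on $\Delta$. If $\eps\ge\eta/2$, then $g\approx1$ and $|E|/\ell\preceq1$, which proves the claim. So assume $\eps<\eta/2$. Then $\varphi(y_*)=1$, and $y_*$ is separated from each end of $\Delta$ by the images of two cells, each of length $\approx1$. We claim that
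\begin{equation}\label{parabola}
g(y)\approx\eps+(y-y_*)^2,\qquad y\in\Delta.
\end{equation}

By the mean value theorem, $\varphi\approx1$ at some point in the image of each of the two end cells. By convexity and positivity, $|\varphi'|\preceq1$ on a neighborhood of $y_*$ of radius $\succeq1$. Hence $|g'(y)|\preceq|y-y_*|$ on a neighborhood of the same kind. Since $g\preceq1$ elsewhere, the upper bound in \eqref{parabola} follows.

Let $y_0>y_*$ be the last point with $g(y_0)=\eta/2$. The lower bound is clear for $y\ge y_0$. There is $y_1>y_0$ with $g'(y_1)\succeq1$, so that $1-\varphi(y_1)\succeq1$. Convexity gives $1-\varphi(y)\succeq y-y_*$ on $[y_*,y_1]$, and $\varphi(y)-1\succeq y_*-y$ for $y<y_*$. Thus $g'(y)/(y-y_*)\succeq1$ for $y\le y_1$, and integration completes the proof of \eqref{parabola}.

For $y=h(x)\le y_*$ we now get
$$1+\frac{x-\alpha}{\ell}\approx1+\int_{h(\alpha)}^y\frac{dt}{g(t)}\approx\frac1{\sqrt\eps+|y-y_*|}\approx g(y)^{-1/2}.$$
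For $y\ge y_*$ the same holds with $\beta-x$ in place of $x-\alpha$. In either case, the corresponding quantity for the other endpoint is $\succeq\eps^{-1/2}\ge g(y)^{-1/2}$. The lemma follows.
\end{proof}

\section{A bound on the quasisymmetric constant}\label{sec:improve}

Here we prove Proposition \ref{improve}. Combining the two theorems of \cite{KL} along a rotation is a technique of \cite{DL,Lim1}, and the use of bubbles to break up a wide family of curves comes from the bubble-wave argument of \cite{Lim1}. We make the curves cross $N$ channels between bubbles, and we show that the width available in each channel is only a power of $\log N$ times $L_n$.

Fix a side and adjacent $n$-cells $A,I$ with $m(A)>m(I)$. Write $\Gamma=\Gamma(A,I)$, $\ell=\ell_n$ and $q=q_{n+1}$. Let $N\ge10$ be an integer and $\lambda=N^{12}$. By \eqref{semi}, it suffices to prove
\begin{equation}\label{goal}
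\cW(\Gamma)\lesssim\frac{\log^4N}{N}\,L_n+C(N),
\end{equation}
where $C(N)$ stands for constants depending only on $N$ and $d$. By \eqref{both}, Lemmas \ref{compare} and \ref{tent} apply with both models $\mu^{S^+}$ and $\mu^{S^-}$.

\medskip\noindent\emph{Step 1. The choice of an iterate.}
We choose an integer $T$ and an interval $J$ such that
$$2(N+1)q\le T<(2N+3)q,\qquad \ell\le|J|\le20\lambda\ell,\qquad I+T\theta\subset J\pmod 1.$$
If $20\lambda\ell\ge1$, we call the level \emph{shallow}, and take any such $T$ and a suitable $J$ of length $1$.

Otherwise the level is \emph{deep}. Let $J=[0,20\lambda\ell]$ and $B_j=[10j\ell,(10j+5)\ell]$ for $1\le j\le\lambda$. Apply the Quasi-Additivity Law to the arcs $\gamma(B_j)$ in $V(J)$. If $B_*$ is the convex hull of the $B_j$, then Lemmas \ref{energy} and \ref{tent} and inequality \eqref{up} give
$$\mathsf X\le W(B_*,J)\lesssim L_n\log^4N,\qquad \mathsf Z\le\sum_jW(B_j,\hat B_j)\lesssim\lambda L_n.$$
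So for some $j$,
\begin{equation}\label{good}
W(B_j,J)\le\mathsf Y/\lambda\lesssim N^{-4}L_n+C(N).
\end{equation}
Since $|\hat A|=3\ell$ and $|B_j|=5\ell$, one of the $q$ admissible values of $T$ satisfies $\hat A+T\theta\subset B_j$ modulo $1$. We take this value. Note that $I\subset\hat A$.

In both cases put $F=f^T$ and $R=m(J)\le1$, and define $r$ by $q_r<T\le q_{r+1}$. The critical points of $F$ on $H$ correspond to the set $Z=Z_T(S^+\cup S^-)$. This set has $O(N)$ points in each $n$-cell, and its complementary intervals have length at most $\ell$. Distinct points of a single orbit segment $Z_T(\{c\})$ are at least $\ell_r$ apart. By \eqref{up} and \eqref{down}, for each sign and $\mu=\mu^{S^\pm}$,
\begin{equation}\label{small}
\mu([x-20\lambda\ell,x+20\lambda\ell])\le e^{C\log^2N}\mu_r(x),\qquad x\in Z_T(S^\pm)+T\theta.
\end{equation}

\medskip\noindent\emph{Step 2. Escaping curves.}
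Let $\Gamma_1$ consist of the curves of $\Gamma$ whose image under $F\circ\pi$ meets $\pi(\{\im z>R\})$. We show that $\cW(\Gamma_1)$ obeys the bound \eqref{goal}.

At a shallow level $q\le20\lambda$, so $\deg F\le C(N)$. The images of the curves start on $H$ and cross the ring $\pi(\{0<\im z<1\})$, which has width $1$. Hence $\cW(\Gamma_1)\le\deg F$.

At a deep level, let $U$ be the component of $F^{-1}(V(J))$ containing $\gamma(A)$. The projection of each curve in $\Gamma_1$ starts on $\gamma(A)$ and leaves $U$. Cover $A$ by $O(N)$ intervals $A_i\subset\hat A$, each bounded by consecutive points of $Z$. Fix $i$, and write
$$A_i+T\theta=[\alpha,\beta]\subset B_j\pmod1,\qquad J_i=[\alpha-\ell_r,\beta+\ell_r].$$
The interval $J_i-T\theta$ contains at most four points of each $Z_T(\{c\})$, $c\in S^+\cup S^-$. By Lemma \ref{pull}, $F$ has degree $O(1)$ on the corresponding pullback of $V(J_i)$. It has degree at most $C(N)$ on $U$.

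By \eqref{small} and Lemma \ref{tent}, each of the pairs
$$\big([\alpha,\alpha+\ell],\,[\alpha-\ell_r,\alpha+2\ell]\big),\qquad \big([\beta-\ell,\beta],\,[\beta-2\ell,\beta+\ell_r]\big)$$
has a test function of energy $O(L_n\log^4N)$. For each pair we use the model $\mu^{S^\pm}$ for which $\alpha$, respectively $\beta$, belongs to $Z_T(S^\pm)+T\theta$. The minimum of the two functions is a test function for $([\alpha,\beta],J_i)$, and its energy is at most the sum of their energies. Hence
$$W([\alpha,\beta],J_i)\lesssim L_n\log^4N.$$

Let $\Lambda_i\supset\gamma(A_i)$ be the component of $F^{-1}(\gamma([\alpha,\beta]))$. The Covering Lemma with $B'=V(J_i)$ and $\kappa=N^2$, together with \eqref{good}, gives
$$\cW(U\setminus\Lambda_i)\lesssim N^{-2}L_n\log^4N+C(N).$$
Summation over $i$ gives the required bound for $\cW(\Gamma_1)$.

\medskip\noindent\emph{Step 3. The remaining curves.}
Take $c\in S$ on the fixed side. The cell $I$ contains at least $N+1$ points of $Z_T(\{c\})$. They bound $N$ intervals $P$ with disjoint interiors and $|P|\ge\ell_r$. By \eqref{small} and Lemma \ref{compare},
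$$\log\big(R/m(P+T\theta)\big)\lesssim L_n\log^4N.$$
The set $Z_T(S)$ cuts each $P$ into $O(N)$ pieces. So there are distinct components $E_1,\dots,E_N\subset I$ of $\R\setminus Z_T(S)$ and a number $0<s\le R$ such that, in the notation of Lemma \ref{branch},
$$|E_i^*|\ge2s,\qquad \log(R/s)\lesssim L_n\log^4N.$$
Let $x_i$ be the midpoint of $E_i^*$. On $\HH$ define $\rho_i(z)=(|z-x_i|+s)^{-1}$ for $|z-x_i|\le2R$, and $\rho_i=0$ elsewhere.

Let $\sigma\in\Gamma\setminus\Gamma_1$. The image under $\Psi$ of the vertical ray from $x_i$ joins a point of $h(I)$ to $\infty$. So it meets $\sigma$ at some point $\Psi(z_0)$. Since $F\circ\pi\circ\Psi=\pi$, we have $\im z_0\le R$. Put $\delta=(\im z_0+s)/2\le R$. The compact set
$$D=\{z\in\overline\HH:\ |z-z_0|\le\delta\}$$
meets $\R$ only in $E_i^*$, and $\rho_i\ge1/(3\delta)$ on $D\cap\HH$. The endpoints of $\sigma$ lie outside $h(I)$, hence outside $\Psi(D)$. Therefore the lift of $\sigma$ through $z_0$ leaves $D$, and its $\rho_i$-length is at least $1/3$.

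Transport the metric $\sum\rho_i$ by the univalent map $\Psi$, and extend it by zero. Every curve of $\Gamma\setminus\Gamma_1$ then has length at least $N/3$. The points $x_i$ are at least $1$ apart and $R\le1$, so the supports of the $\rho_i$ overlap at most five times. The area is therefore $O(N\log(1+2R/s))$, and
$$\cW(\Gamma\setminus\Gamma_1)\lesssim\frac{\log^4N}{N}\,L_n.$$
This proves \eqref{goal} and Proposition \ref{improve}.\qed

\section{Realization and rigidity}

\subsection{Necessity and the bound on the dilatation}\label{sec:necessity}

Let $H$ be a Herman quasicircle. By Propositions \ref{finite} and \ref{scaling}, the ratio $m^\pm_n/m^\pm_{n-1}$ is comparable to $w_n^{S^\pm}$, with constants depending on $f$. If $c\in S^+$, then $m_n^+(c)/m_{n-1}^+(c)$ is bounded below. Since the welding is quasisymmetric, so is $m_n^-(c)/m_{n-1}^-(c)$. Hence $a_{n+1}\dist(q_nc,q_nS^-)$ is bounded. Exchanging the sides, we get $M<\infty$.

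Now apply \eqref{apriori} and \eqref{both} with the constant gauge $b=1+\log(1+M)$. By Lemma \ref{compare}, both $h^\pm$ are $e^{Cb}$-quasisymmetric as functions of a primitive of $\mu^{S^+}$. By the Beurling--Ahlfors theorem, the welding has an $e^{Cb}$-quasiconformal extension commuting with $z\mapsto z+1$. So $H$ is a $(2+M)^C$-quasicircle.

\subsection{Realization}

Fix $c_0\in S^+$, and normalize all maps by $\gamma(c_0)=1$.

\begin{lemma}\label{limit}
Let $f_k$ have Herman quasicircles with the same combinatorics and with rotation numbers $\theta_k$ converging to an irrational $\theta$. Suppose that for some $B\ge1$ all $f_k$ satisfy $\log(1+M_n)\le B\log(n+3)$ for all $n$. Then, along a subsequence, $f_k\to f$ and $\gamma_k\to\gamma$ uniformly, where $\gamma$ parametrizes a Herman curve of $f$ with rotation number $\theta$ and the same combinatorics.
\end{lemma}

\begin{proof}
In this proof constants may depend on $B$, but not on $k$.

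\emph{The curves converge.} By \eqref{apriori}, $K_n\le\frac14\log(n+3)+C$. Fix $x$ and put $J_n=[x-\ell_n,x+\ell_n]$. By \eqref{decay}, the $m^\pm$-mass of each half of $J_n$ drops by a factor of at least $e^{\sqrt j/C}$ between the levels $j^2+2$ and $(j+1)^2$, for $j\ge2$. At these levels the masses of the two halves differ by a factor $O(\sqrt j)$. So for $j\ge j_0$ the second part of Lemma \ref{energy} applies to $J_{(j+1)^2}\subset J_{j^2+2}\subset J_{j^2}$. With \eqref{both} and Lemma \ref{tent}, it gives
$$\operatorname{mod}\big(V(J_{j^2})\setminus\overline{V(J_{(j+1)^2})}\big)\gtrsim1/\log j.$$
These rings are nested, their bounds have a divergent sum, and they separate $\gamma_k(x)$ from $0$ and $\infty$. Also $\ell_n(\theta_k)\to\ell_n(\theta)>0$ for each $n$. By the Gr\"otzsch inequality and Teichm\"uller's modulus theorem, the maps $\log\gamma_k$ are equicontinuous. A subsequence of $\gamma_k$ thus converges to a loop $\gamma$ which winds once around $0$.

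If $y\ne x$ in $\R/\Z$, one of these rings separates $\gamma_k(J')$ from $\gamma_k(y)$ and $\infty$ for all large $k$, where $J'$ is a fixed neighborhood of $x$. Hence $\diam\gamma_k(J')\le C(x,y)|\gamma_k(x)-\gamma_k(y)|$. So a fiber of $\gamma$ with at least two points would be open and closed. Since $\gamma$ is not constant, it is injective.

\emph{The maps converge.} Pass to a subsequence for which $f_k\to f$ locally uniformly off a finite set, with $f$ rational or constant. The relation $f(\gamma(x))=\gamma(x+\theta)$ holds for all but finitely many $x$, so $f$ is not constant.

The distinct critical values of $f_k$ have distinct limits. So for any point $z$, a small disk $D$ about $f(z)$ contains at most one critical value of $f_k$, and the components of $f_k^{-1}(D)$ are simply connected. For large $k$, the map $f_k$ sends a fixed small circle around $z$ into $D$. Hence it sends one of the two disks bounded by this circle into $D$. This must be the small disk, because $f$ is surjective. Thus the $f_k$ are normal near $z$, and $f_k\to f$ uniformly on the sphere. The critical points converge with their multiplicities, so $\gamma$ parametrizes a Herman curve of $f$.

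\emph{The combinatorics persists.} The boundaries of the bubbles at $\gamma_k(c)$ are closed lifts of the loop $\gamma_k$ under $f_k$. Along a subsequence they converge to closed lifts of $\gamma$ at $\gamma(c)$, each lying in the closure of the same side. The limits differ from each other and from $H$, since lifts cannot merge at regular points of $f$. So $f$ has at least as many bubbles as $f_k$ on each side at each $c$. The total numbers agree, so equality holds.
\end{proof}

Suppose that $M_n$ grows at most polynomially, and let $\theta_k=[a_1,\dots,a_k,1,1,\ldots]$. The numbers $M_n$ for $\theta_k$ agree with those for $\theta$ when $n<k$, and are at most $1/2$ when $n\ge k$. Theorem \ref{lim} provides maps $f_k$, and Lemma \ref{limit} proves part 3) of the Main Theorem.

If $M<\infty$, the curves of $f_k$ have uniformly bounded dilatation by Section \ref{sec:necessity}. By compactness of normalized quasiconformal maps, the limit is a quasicircle. This completes the proof of part 1).

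\subsection{Rigidity}

Let $\cX$ be the set of normalized maps having a Herman quasicircle with the given data. It is compact by Section \ref{sec:necessity} and Lemma \ref{limit}.

\begin{lemma}
Any two maps $f,\tilde f\in\cX$ are conjugate by a quasiconformal map fixing $0$, $1$ and $\infty$.
\end{lemma}

\begin{proof}
This is the standard pullback argument. By Lemma \ref{compare}, the maps $\tilde h^\pm\circ(h^\pm)^{-1}$ are quasisymmetric. So $\tilde\gamma\circ\gamma^{-1}$ extends to a quasiconformal map $\phi_0$ of the sphere which fixes $0$ and $\infty$ and is conformal near them.

The two maps have the same number of bubbles on each side at corresponding points. Hence $\phi_0$ has a lift $\phi_1$ which satisfies $\tilde f\circ\phi_1=\phi_0\circ f$ and agrees with $\phi_0$ on $H\cup\{0,\infty\}$. It is defined on $U^\pm$ by lifting through the coverings of degree $d_\pm$, and on the bubbles by univalent inverse branches. By the Alexander trick, $\phi_0$ and $\phi_1$ are isotopic relative to $H\cup\{0,\infty\}$.

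Repeated lifting gives maps $\phi_k$ of the same dilatation, with $\tilde f\circ\phi_{k+1}=\phi_k\circ f$ and $\phi_{k+1}=\phi_k$ on $f^{-k}(H)$. Let $(\phi,\phi')$ be a subsequential limit of $(\phi_k,\phi_{k+1})$. By Lemma \ref{bubbles}, both maps are conformal on the Fatou set, and they agree on the Julia set $\overline{\bigcup f^{-k}(H)}$. Apply the maximum principle to $\phi-\phi'$ on each bounded Fatou component, and to $1/\phi-1/\phi'$ on the unbounded one. It gives $\phi=\phi'$.
\end{proof}

We finish with a variant of Sullivan's open-closed argument. Write the maps of $\cX$ as $P/Q$ in lowest terms with $Q(0)=1$. Choose $f\in\cX$ for which the vector of coefficients has maximal Euclidean norm.

Suppose that $\tilde f\in\cX$ differs from $f$. The conjugacy from $f$ to $\tilde f$ has an $f$-invariant Beltrami coefficient $\xi\ne0$. Integrating $t\xi$, with $0$, $1$ and $\infty$ fixed, gives a holomorphic family $f_t\in\cX$, $|t|<1/\|\xi\|_\infty$, with $f_0=f$ and $f_1=\tilde f$. The norm of its coefficient vector has a maximum at $t=0$, so the family is constant. This contradiction completes the proof of part 2).

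\section{Cross-ratio inequality}\label{sec:cross}

It remains to prove Proposition \ref{finite}. It is a form of the Herman--\'Swi\k{a}tek bound, which Petersen \cite{Pe} proved for quasicircles. We include a short proof in our notation. As in \cite{Sw} and \cite[\S7]{Ga}, cross-ratios are measured by conformal moduli, so that only the passages through critical points contribute to the distortion.

In this section constants may depend on $f$. Fix a side. Each $K_n$ is finite, so we may take $n$ so large that $m(\hat A)<1/2$ for every $n$-cell $A$. Call an $n$-cell $A$ \emph{$\tau$-good} if $m(A)\le\tau\,m(I)$ for both adjacent $n$-cells $I$.

\begin{lemma}\label{cross}
If $A+k\theta$ is $\tau$-good for some $0\le k\le2q_{n+1}$, then $A$ is $\tau'$-good, where $\tau'$ depends only on $\tau$ and $f$.
\end{lemma}

\begin{proof}
Let $A'=A+k\theta$. The pair $(A',\hat A')$ has a test function, piecewise affine in the coordinate $h$, whose energy on the fixed side is at most $C(\tau)$. Its energy on the other side is comparable, because the welding extends quasiconformally. By Lemma \ref{energy}, $W(A',\hat A')\le C(\tau)$.

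By Lemma \ref{pull}, $f^k$ has bounded degree on the pullback $U\supset\gamma(A)$ of $V(\hat A')$. Let $I$ be a cell adjacent to $A$ with $m(I)<m(A)$. The curves of $\pi(\Gamma(A,I))$ join $\gamma(A)$ to $H\setminus\gamma(\hat A)$, so they leave $U$. Their width is therefore at most $\deg(f^k|_U)\,W(A',\hat A')$. Now use \eqref{semi}.
\end{proof}

Let $A_0$ be an $n$-cell of least mass; it is $1$-good. The cells $A_0$, $A_0-q_n\theta$ and $A_0-2q_n\theta$ are consecutive modulo $1$, and all three are $C$-good by Lemma \ref{cross}. So their union $P$ has mass at most $Cm(A_0)$. By the choice of $A_0$, every $n$-cell in $P$ is $C$-good.

Since $|P|=3\ell_n$, every $n$-cell $A$ has a translate $A+k\theta\subset P$ modulo $1$ with $0\le k<q_{n+1}$. By Lemma \ref{cross} again, all $n$-cells are $C'$-good, with $C'$ independent of $n$. This proves Proposition \ref{finite}.\qed

\end{document}
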